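\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\Sv}{\mathsf{S}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
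\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Pair}{\mathsf{Pair}}

\begin{document}

\title{{\huge\sffamily Algebraic local models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when a complex analytic singularity becomes algebraic in suitable coordinates: the only obstruction is a transcendental relation among its moduli. It follows that every compact complex space is locally algebraic, as is the twisted pair groupoid of any effective divisor on a compact complex manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

Near each of its points, an effective divisor on a complex curve is given by an equation of the form $z^k=0$.

This elementary fact supports the approach to meromorphic connections developed by Gualtieri, Li and Pym~\cite{GLP}. They attach to a divisor $\D$ on a curve $\X$ a Lie groupoid over which the solutions of a singular differential equation extend holomorphically. They can describe this groupoid, and compute with it, because near $\D$ it is modelled on an algebraic groupoid $\Pair(\mathbb{A}^1,k\cdot 0)$. In several variables such a model need not exist. Whitney~\cite{Whitney} found a surface in $\CC^3$ that is not algebraic in any system of holomorphic coordinates: it consists of five sheets through a line, and two cross-ratios of the sheets satisfy a transcendental relation. We are therefore led to a basic question of analytic geometry. Which singularities have algebraic local models?

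Isolated singularities do, by the work of Samuel~\cite{Samuel} and Artin~\cite{Artin69}; see also Elkik~\cite{Elkik}. The underlying principle, finite determinacy, extends to certain non-isolated singularities once the singular locus is fixed~\cite{Pellikaan}. For arbitrary germs, Mostowski~\cite{Mostowski} proved that an algebraic model always exists up to homeomorphism. We know of no earlier criterion for the existence of a model up to biholomorphism.

In this paper we show that Whitney's obstruction is the only one. The algebraic invariants of the jets of a germ cut it into strata, and restrict to meromorphic functions on each stratum, which we call moduli. We prove that the germ is algebraizable if and only if, on every stratum, moduli that are analytically dependent are also algebraically dependent (Theorem~\ref{thm:criterion}). The proof passes through a class $\kappa$ of Kodaira--Spencer type, formed with K\"ahler differentials in place of holomorphic ones:
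\[
\text{algebraizable}\quad\Longleftrightarrow\quad \kappa=0\quad\Longleftrightarrow\quad\text{no stratum has transcendental moduli.}
\]
The support of $\kappa$ is the set of points with no algebraic model, which is thereby seen to be an analytic set without isolated points.

On a compact variety, analytic and algebraic dependence of meromorphic functions are the same thing. The criterion then gives our main application: \emph{every compact complex space is locally algebraic} (Corollary~\ref{cor:compact}). No assumption is made on the singularities, and the space need not be reduced or K\"ahler. Local algebraicity, which has served as a hypothesis in the study of singular K\"ahler spaces~\cite{CGGN}, is thus automatic. The same holds for divisors, coherent sheaves and polar parts on compact complex manifolds. A second application concerns divergent series: a formal singularity whose logarithmic Lie algebroid has finitely many orbits becomes convergent, and indeed algebraic, after a change of coordinates (Theorem~\ref{thm:holonomic}).

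The method applies to data that are not constrained by differential equations. It does not provide algebraic models for arbitrary Lie algebroids, or for flat connections with prescribed Stokes data.

\vspace{1em}
\noindent{\it Organization of the paper:}
\vspace{1ex}

Section~\ref{sec:germs} sets up an equivalence relation that treats spaces, divisors and polar parts at once, and defines $\kappa$. Sections~\ref{sec:models} and~\ref{sec:moduli} contain the two halves of the argument: the first builds an algebraic model when $\kappa$ vanishes, and the second detects $\kappa$ by finite jets. The applications to compact spaces and groupoids are in Section~\ref{sec:compact}.

\section{Germs and their obstruction classes}\label{sec:germs}

We write $R$ for either of the rings $\CC\{x\}$ and $\CC[[x]]$ in the variables $x=(x_1,\dots,x_n)$, with maximal ideal $\m$ and partial derivatives $\partial_i$. We fix a finite-dimensional vector space $V$ and a connected algebraic subgroup $\G\subset\GL(V)$, whose Lie algebra $\g$ has basis $e_1,\dots,e_q$.

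\subsection{Equivalence of germs}

Recall that a power series is algebraic over $\CC[x]$ exactly when it is the expansion of a regular function on a smooth variety, in \'etale coordinates centred at a point. Such series converge.

\begin{definition}
A \defn{germ} is an element $f\in V\otimes R$. Two germs $f,f'$ are \defn{equivalent} if $f'=U\cdot\phi(f)$, where $\phi$ is a $\CC$-algebra automorphism of $R$ and $U\in\G(R)$. A germ is \defn{algebraizable} if it is equivalent to one whose components are algebraic series.
\end{definition}

\begin{example}[Complex spaces]\label{ex:spaces}
Let $\G=\GL(V)$, and let $I_f$ be the ideal generated by the components of $f$. Then $f$ and $f'$ are equivalent if and only if $R/I_f\cong R/I_{f'}$. Indeed, an isomorphism of the quotients lifts to an automorphism of $R$, and two generating systems of equal length for an ideal in a local ring differ by an invertible matrix. A scheme of embedding dimension at most $n$ at a point embeds locally in a smooth $n$-dimensional variety. Hence, for $I_f\ne R$, the germ $f$ is algebraizable precisely when $R/I_f$ is the analytic, or the completed, local ring of a scheme of finite type over $\CC$ at a closed point.\qed
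\end{example}

\begin{example}[Divisors, functions and modules]\label{ex:others}
The scalar action of $\CC^*$ on $\CC$ describes effective divisors, and its scalar action on $\CC^2$ describes meromorphic functions. The action of $\GL_a\times\GL_b$ on $a\times b$ matrices describes modules, since two presentations of the same size of a module over a local ring are equivalent. Products of these representations describe several objects in one system of coordinates.\qed
\end{example}

\begin{example}[Exponential factors]\label{ex:exp}
Consider the diagonal flat connection $d+\mathrm{diag}(dq_1,\dots,dq_r)$, where $q_j=h_j/g$. Adding elements of $R$ to the $q_j$ changes it by a gauge transformation. Its polar parts are recorded by the germ $(g,h_1,\dots,h_r)$, for the group of transformations
\[
(g,h_j)\longmapsto (ug,\ uh_j+w_jg),\qquad u\in\CC^*,\ w_j\in\CC .
\]
Connections of this kind are the formal models at irregular singularities.\qed
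\end{example}

\begin{example}[Whitney's surface, part I]\label{ex:whitney}
The divisor in $(\CC^3,0)$ with equation
\[
xy\,(y-x)\bigl(y-(3+z)x\bigr)\bigl(y-4e^{z}x\bigr)=0
\]
has five smooth sheets meeting along the $z$-axis. It is not algebraizable~\cite{Whitney}.\qed
\end{example}

Infinitesimal equivalences move $f$ in the directions of the submodule $T_f$ below, and we write $N_f$ for the quotient:
\begin{equation}\label{eq:tangent}
T_f=\sum_i R\,\partial_if+\sum_l R\,e_lf\ \subset\ V\otimes R,\qquad N_f=(V\otimes R)/T_f .
\end{equation}
A vector field $\xi=\sum\xi_i\partial_i$ is \defn{logarithmic} if $\xi f\in\sum_l R\,e_lf$. These vector fields form a module $\sA_f$ closed under the bracket, namely the image of the anchor of the pullback along $f$ of the action algebroid $\g\ltimes V$. In Example~\ref{ex:spaces}, they are the vector fields preserving $I_f$.

\subsection{The obstruction class}

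For a $\CC$-algebra $B$, let $\delta:B\to\Omega_B$ be the universal $\CC$-linear derivation. No continuity is imposed, so that $\Omega_R$ is very large: for instance $\delta(e^{x_1})\ne e^{x_1}\delta x_1$, because $e^{x_1}$ is transcendental. We control this module by means of N\'eron desingularization. A homomorphism of rings is called regular if it is flat with geometrically regular fibres.

\begin{theorem}[Popescu~\cite{Popescu}]\label{thm:popescu}
If $B\to B'$ is a regular homomorphism of Noetherian rings, then $B'$ is a filtered colimit of smooth $B$-algebras of finite type.
\end{theorem}

The theorem applies to $\CC\to R$, to $\CC[x]\to\CC[[x]]$, and to the completion map of an excellent local ring such as $\CC\{x\}$. K\"ahler differentials commute with filtered colimits, so the first case shows that $\Omega_R$ is a \emph{flat} $R$-module.

The formulae~\eqref{eq:tangent} make sense over any $\CC$-algebra $B$ with derivations $\partial_1,\dots,\partial_n$, and we give the next definition in this generality.

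\begin{definition}
The \defn{obstruction class} of $f\in V\otimes B$ is the image
\[
\kappa_f\in N_f\otimes_B\Omega_B
\]
of $\delta f\in V\otimes\Omega_B$. Its annihilator is denoted by $\fa_f(B)\subset B$, or by $\fa_f$ when $B=R$.
\end{definition}

Thus $\kappa_f=0$ means that $\delta f=\sum_i\partial_if\,\omega_i+\sum_l e_lf\,\eta_l$ for some $\omega_i,\eta_l\in\Omega_B$. The idea of measuring transcendence by a Kodaira--Spencer map on abstract derivations comes from the theory of fields of definition; see Buium~\cite{Buium}. Here the derivations are linear over the constants, and it is the functions that may be transcendental.

\begin{lemma}\label{lem:invariance}
If $f'=U\cdot\phi(f)$, then $\fa_{f'}=\phi(\fa_f)$. If $f$ is algebraizable, then $\kappa_f=0$.
\end{lemma}

\begin{proof}
By the chain rule $T_{\phi(f)}=\phi(T_f)$, and $\phi$ acts on $\Omega_R$ compatibly with $\delta$. This settles the case $U=1$. Since $\G$ is algebraic, pulling back its Maurer--Cartan form gives
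\[
U^{-1}\delta U\in\g\otimes\Omega_R,\qquad U^{-1}\partial_iU\in\g\otimes R .
\]
Moreover, conjugation by $U$ preserves $\g\otimes R$. It follows that $T_{Uf}=UT_f$, and that the resulting isomorphism $N_f\cong N_{Uf}$ takes $\kappa_f$ to $\kappa_{Uf}$.

Let $h$ be an algebraic series, with minimal polynomial $P(x,y)$. Differentiating $P(x,h)=0$ shows that the nonzero element $P_y(x,h)$ annihilates $\delta h-\sum\partial_ih\,\delta x_i$. A flat module is torsion-free, so $\delta h=\sum\partial_ih\,\delta x_i$. Hence $\kappa_f=0$ when the components of $f$ are algebraic.
\end{proof}

\subsection{Dependence on the base point}

\begin{lemma}\label{lem:basechange}
Let $B\to B'$ be a regular homomorphism of Noetherian $\CC$-algebras that commutes with the derivations $\partial_i$. Then $\fa_f(B')=\fa_f(B)\,B'$ for every $f\in V\otimes B$.
\end{lemma}

\begin{proof}
If $S$ is a smooth $B$-algebra, the map $\Omega_B\otimes_BS\to\Omega_S$ is a split injection. Tensoring with $N_f$ and taking the colimit of Theorem~\ref{thm:popescu}, we obtain an injection
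\[
(N_f\otimes_B\Omega_B)\otimes_BB'\longrightarrow N_f\otimes_B\Omega_{B'},
\]
which takes $\kappa_f\otimes1$ to the obstruction class over $B'$. The annihilator of an element commutes with flat base change.
\end{proof}

\begin{proposition}\label{prop:coherent}
Let $f:\U\to V$ be holomorphic on an open set $\U\subset\CC^n$. The ideals $\fa_f(\sO_x)$, for $x\in\U$, are the stalks of a coherent ideal sheaf.
\end{proposition}

\begin{proof}
Let $B$ be the ring of functions holomorphic near a closed polydisc in $\U$. It is Noetherian by Frisch's theorem~\cite{Frisch}. Its maximal ideals are those of the points of the polydisc, with completions $\widehat\sO_x$. So $B$ is a regular ring whose maximal ideals have height $n$ and residue field $\CC$, and it has derivations with $\partial_ix_j=\delta_{ij}$. Such a ring is excellent~\cite[Theorem 102]{Matsumura}.

Both $B\to\widehat\sO_x$ and $\sO_x\to\widehat\sO_x$ are therefore regular. By Lemma~\ref{lem:basechange}, the ideals $\fa_f(B)$ and $\fa_f(\sO_x)$ have the same extension to $\widehat\sO_x$. Faithful flatness gives $\fa_f(\sO_x)=\fa_f(B)\sO_x$, and $\fa_f(B)$ is finitely generated.
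\end{proof}

The zero set of this sheaf is a closed analytic subset $\Sigma_f\subset\U$, which we call the \defn{transcendental locus} of $f$.

\section{Construction of algebraic models}\label{sec:models}

We now prove the converse of the second statement in Lemma~\ref{lem:invariance}. The plan is to join $f$ to an algebraic germ by a path, and to trivialize the path by the homotopy method of Mather~\cite{Mather}. Paths of this kind come from the parametrized form of Artin approximation due to P\l oski~\cite{Ploski}, which was used for topological algebraization in~\cite{BPR}. Our task is to choose a path that is analytically trivial, and this requires two applications of Theorem~\ref{thm:popescu}.

\subsection{Deformation to an algebraic germ}

In this subsection $R=\CC[[x]]$. The first step exhibits $f$ as the pullback of an algebraic map, all of whose derivatives pull back into $T_f$.

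\begin{lemma}\label{lem:presentation}
Suppose that $\kappa_f=0$. Then there exist a smooth $\CC$-algebra $S$ of finite type, elements $z_1,\dots,z_m\in S$ whose differentials form a basis of $\Omega_S$, an element $F\in V\otimes S$ and a homomorphism $\zeta:S\to R$ such that
\[
\zeta(F)=f,\qquad \zeta(F_a)\in T_f\quad(1\le a\le m),
\]
where $\delta F=\sum_aF_a\,\delta z_a$.
\end{lemma}

\begin{proof}
Write $R$ as a filtered colimit of smooth $\CC$-algebras $S$, so that $N_f\otimes_R\Omega_R$ is the colimit of the modules $N_f\otimes_S\Omega_S$. At some stage $f$ is the image of an element $F$, and at some later stage the class of $\delta F$ in $N_f\otimes_S\Omega_S$ is zero. After inverting an element of $S$ that is a unit in $R$, we may assume that $\Omega_S$ has a basis $\delta z_1,\dots,\delta z_m$. The vanishing of the class then says that each $\zeta(F_a)$ is zero in $N_f$.
\end{proof}

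\begin{lemma}\label{lem:path}
Suppose that $\kappa_f=0$, and let $R'=\CC[s][[x]]$. Then there is a family $f_s\in V\otimes R'$ such that $f_0$ has algebraic components, $f_1=f$, and
\begin{equation}\label{eq:path}
\partial_sf_s\in\m^2\,T_{f_s},
\end{equation}
where $T_{f_s}$ is formed over $R'$ with the derivations $\partial_1,\dots,\partial_n$.
\end{lemma}

\begin{proof}
Take $S,F,\zeta$ as in Lemma~\ref{lem:presentation}, and put $\hat c_{ib}=\partial_i\zeta(z_b)$. By the chain rule, $\partial_if=\sum_b\hat c_{ib}\,\zeta(F_b)$. Since $\zeta(F_a)\in T_f$, there are series $\hat\lambda_{ai}$ and $\hat\mu_{al}$ such that $(\zeta,\hat c,\hat\lambda,\hat\mu)$ solves the equations
\begin{equation}\label{eq:system}
F_a=\sum_{i,b}\lambda_{ai}\,c_{ib}\,F_b+\sum_l\mu_{al}\,e_lF,\qquad 1\le a\le m .
\end{equation}
We regard the $c_{ib}$ as independent unknowns, so that these equations are algebraic. Let $S_1$ be the quotient of $S[x,c,\lambda,\mu]$ that they define. Our solution is a homomorphism of $\CC[x]$-algebras $S_1\to R$, and by Theorem~\ref{thm:popescu} it factors through a smooth $\CC[x]$-algebra $S_2$.

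Complete $x$ to a system of \'etale coordinates $(x,w)$ on $S_2$, centred at the point determined by $\m$. The elements of $S_2$ expand as algebraic series in $(x,w)$, and the map to $R$ is the substitution of a tuple $\hat w$ of series in $\m$. Let $w^0$ be the linear part of $\hat w$. Substituting
\[
w=w^0+s(\hat w-w^0)
\]
gives a homomorphism $\zeta_s:S_1\to R'$. It is the original solution at $s=1$, it takes values in algebraic series at $s=0$, and it is independent of $s$ modulo $\m^2$. We set $f_s=\zeta_s(F)$.

Let $P$ be the $R'$-module generated by the vectors $\zeta_s(F_a)$. Modulo $\m$ we have
\[
\zeta_s(c_{ib})\equiv\hat c_{ib}=\partial_i\zeta(z_b)\equiv\partial_i\zeta_s(z_b).
\]
By the chain rule, $\sum_b\zeta_s(c_{ib}F_b)$ therefore differs from $\partial_if_s$ by an element of $\m P$. Applying $\zeta_s$ to~\eqref{eq:system}, we find that $P\subset T_{f_s}+\m P$. The ideal $\m R'$ lies in the Jacobson radical of $R'$, so Nakayama's lemma gives $P\subset T_{f_s}$. Finally,
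\[
\partial_sf_s=\sum_a\partial_s\zeta_s(z_a)\,\zeta_s(F_a)\in\m^2P,
\]
which proves~\eqref{eq:path}.
\end{proof}

\subsection{Integration of the deformation}

Let $A_k=\CC[u_1,\dots,u_n]/(u)^{k+1}$. The pairs $(\phi,U)$, with $\phi$ an automorphism of $A_k$ and $U\in\G(A_k)$, form a connected algebraic group $\KK^k$. It acts linearly on the space of $k$-jets $J^k=V\otimes A_k$. The inverse limit of the groups $\KK^k$ is the group of formal equivalences.

\begin{theorem}\label{thm:kappa}
A formal or convergent germ $f$ is algebraizable if and only if $\kappa_f=0$.
\end{theorem}

\begin{proof}
Necessity is part of Lemma~\ref{lem:invariance}. Suppose that $\kappa_f=0$ and that $R=\CC[[x]]$. By Lemma~\ref{lem:path},
\[
\partial_sf_s=(\xi_s+b_s)f_s,
\]
where $\xi_s$ is a vector field in $x$ and $b_s$ is $\g$-valued, both with coefficients in $\m^2R'$. Modulo $\m^{k+1}$, the operator $\xi_s+b_s$ is a polynomial path in the Lie algebra of $\KK^k$. Let $\gamma_s\in\KK^k$ solve $\partial_s\gamma_s=(\xi_s+b_s)\gamma_s$ with $\gamma_0=1$. The $k$-jets of $\gamma_sf_0$ and $f_s$ satisfy the same linear differential equation and agree at $s=0$, so they are equal. The elements $\gamma_1$ are compatible as $k$ varies. They define a formal equivalence between the algebraic germ $f_0$ and $f$.

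If $f$ is convergent, its class also vanishes over $\CC[[x]]$. We obtain a formal solution $(\phi,U)$ of the analytic equations
\[
f(x)=U\cdot f_0(\phi),\qquad U\in\G .
\]
Artin's theorem~\cite{Artin68} states that a formal solution of a system of analytic equations agrees, to any given order, with a convergent solution. Agreement modulo $\m^2$ ensures that the convergent solution is an equivalence.
\end{proof}

\begin{corollary}\label{cor:locus}
Let $f:\U\to V$ be holomorphic. The set of points at which the germ of $f$ is not algebraizable is the closed analytic set $\Sigma_f$.\qed
\end{corollary}

\section{Moduli along subvarieties}\label{sec:moduli}

The class $\kappa_f$ lies in a module that is not finitely generated, and is difficult to compute directly. In this section we show that at the generic points of its support it is detected by a finite jet.

\subsection{Algebraic and analytic numbers of moduli}

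Let $\p\subset R$ be a prime of height $h$ with residue field $K$, and let a bar denote reduction to $K$. The tangent space to the corresponding subvariety at its generic point is
\[
\Theta=\Bigl\{v\in K^n\ :\ \sum_i v_i\,\overline{\partial_ig}=0\ \text{ for all }g\in\p\Bigr\}.
\]
By the Jacobian criterion it has dimension $n-h$. Each $v\in\Theta$ acts on $K$ as the derivation $\bar g\mapsto\sum v_i\overline{\partial_ig}$. Only the elements of $\CC$ are killed by all of $\Theta$. Indeed, Noether normalization makes $K$ a finite extension of the fraction field of a power series ring, whose partial derivatives extend to a basis of $\Theta$.

Taylor expansion at the generic point is the ring homomorphism
\[
j^k:R_\p\longrightarrow K\otimes A_k,\qquad j^kg=\sum_{|\alpha|\le k}\overline{\partial^\alpha g}\;\frac{u^\alpha}{\alpha!}.
\]
Thus $j^kf$ is a $K$-point of $J^k$. Let $\Z_k\subset J^k$ be the smallest closed $\KK^k$-invariant subvariety, defined over $\CC$, that contains this point. It is irreducible because $\KK^k$ is connected. By minimality, $j^kf$ avoids every proper closed invariant subset of $\Z_k$. In particular it is a smooth point, its orbit has the generic dimension, and every invariant rational function on $\Z_k$ is defined there.

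Write $T\Z_k$ for the tangent space at $j^kf$. It contains the tangent space to the orbit,
\[
O_k=\sum_i\,(u)\cdot j^k(\partial_if)+\sum_l K[u]\cdot j^k(e_lf),
\]
as well as the vectors $v(j^kf)=\sum_iv_i\,j^k(\partial_if)$ for $v\in\Theta$. Let $M_k$ be the span of $O_k$ and these vectors, so that
\[
O_k\subset M_k\subset T\Z_k .
\]

\begin{definition}
The \defn{algebraic} and \defn{analytic numbers of moduli} of order $k$ at $\p$ are
\[
a_k=\dim_K T\Z_k/O_k,\qquad r_k=\dim_K M_k/O_k .
\]
We say that $f$ has \defn{transcendental moduli} at $\p$ if $r_k<a_k$ for some $k$.
\end{definition}

By Rosenlicht's theorem~\cite{Rosenlicht}, the field of invariant rational functions on $\Z_k$ has transcendence degree equal to the codimension of a generic orbit, which is $a_k$. Evaluation at $j^kf$ embeds this field in $K$, and we call the elements of its image the \defn{moduli} of order $k$. The differentials of the invariants vanish on $O_k$. At a general point of $\Z_k$, and hence by invariance at $j^kf$, they cut out $O_k$ exactly. So $r_k$ is the largest number of moduli whose differentials are independent on $\Theta$.

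For a holomorphic map $f$, we write $j^k_xf\in J^k$ for the jet at the point $x$. If $\Sv$ is the subvariety defined by $\p$, then $\Z_k$ is the Zariski closure of the union of the orbits of the jets $j^k_xf$, $x\in\Sv$. An equivalence changes these jets by elements of $\KK^k$, so it preserves $\Z_k$, $a_k$ and $r_k$.

\begin{example}[Whitney's surface, part II]
In Example~\ref{ex:whitney}, let $\p$ be the ideal of the $z$-axis. The $5$-jet at $(0,0,z)$ is the equation of five planes through a line, and its orbit is determined by the two cross-ratios $3+z$ and $4e^z$, up to finitely many choices. These functions are algebraically independent, so $a_5=2$, whereas $r_5=1$.\qed
\end{example}

\subsection{The components of the transcendental locus}

\begin{theorem}\label{thm:minimal}
Let $f$ be a formal or convergent germ. Then $f$ has transcendental moduli at every prime that is minimal over $\fa_f$.
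\end{theorem}

\begin{proof}
Let $\p$ be minimal over $\fa_f$, and suppose that $M_k=T\Z_k$ for all $k$. Write $j^kf=\sum f_\alpha u^\alpha$ with $f_\alpha\in V\otimes K$. The equations of $\Z_k$ have coefficients in $\CC$. Applying $\delta$ to them shows that $\sum u^\alpha\delta f_\alpha$ belongs to $T\Z_k\otimes_K\Omega_K$. Now $M_k$ is contained in the $K[u]$-module generated by $j^k(T_f)$, and so
\begin{equation}\label{eq:jetvanish}
\sum_{|\alpha|\le k}u^\alpha\,\delta f_\alpha\ \in\ \bigl(K[u]\cdot j^k(T_f)\bigr)\otimes_K\Omega_K .
\end{equation}

We next restrict to a transverse slice. Let $g_1,\dots,g_h$ be a regular system of parameters of $R_\p$. By the Jacobian criterion, we may number the coordinates so that the matrix $(\overline{\partial_ig_j})_{i,j\le h}$ is invertible. For $k\geq1$, composing $j^k$ with the substitution $u_{h+1}=\dots=u_n=0$ gives a local homomorphism
\[
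\tau:R_\p\longrightarrow C=K[u_1,\dots,u_h]/(u)^{k+1}.
\]
It is bijective on residue fields and on cotangent spaces, so it induces an isomorphism $R_\p/\p^{k+1}R_\p\cong C$. Let $C'=C/(u)^k$. Since a derivation takes the $(k+1)$st power of an ideal into the $k$th, the conormal sequences for $R_\p\to C$ and $K[u_1,\dots,u_h]\to C$ give
\[
\Omega_R\otimes_RC'\ \cong\ \Omega_C\otimes_CC'\ \cong\ (C'\otimes_K\Omega_K)\oplus\bigoplus_{i\le h}C'\,\delta u_i .
\]
Under this isomorphism, $\delta f$ becomes
\[
\sum_\alpha u^\alpha\,\delta f_\alpha+\sum_{i\le h}\tau(\partial_if)\,\delta u_i,
\]
where $\alpha$ now involves only the first $h$ variables. The second sum has coefficients in the image of $(T_f)_\p$. So does the first, by the restriction of~\eqref{eq:jetvanish}. Writing $N=(N_f)_\p$, we conclude that
\begin{equation}\label{eq:modp}
\kappa_f\ \text{ maps to zero in }\ (N/\p^kN)\otimes_R\Omega_R\quad\text{for every }k .
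\end{equation}

It remains to use the minimality of $\p$. It implies that some power $\p^e$ annihilates the image of $\kappa_f$ in $N\otimes_R\Omega_R$. Let $N'\subset N$ be the submodule killed by $\p^e$. Since $\Omega_R$ is flat, this image lies in $N'\otimes_R\Omega_R$. The module $N$ is finitely generated over $R_\p$, so by the Artin--Rees lemma $N'\cap\p^kN=0$ for large $k$. Using flatness again, the map
\[
N'\otimes_R\Omega_R\longrightarrow(N/\p^kN)\otimes_R\Omega_R
\]
is injective. By~\eqref{eq:modp}, the class $\kappa_f$ vanishes after localization at $\p$. This contradicts $\fa_f\subset\p$.
\end{proof}

At the maximal ideal we have $K=\CC$, so $\Z_k$ is the closure of a single orbit and $a_k=0$. Hence $\m$ is never minimal over $\fa_f$, and we obtain the following generalization of Artin's theorem on isolated singularities.

\begin{corollary}\label{cor:isolated}
The transcendental locus has no isolated points: a holomorphic map that is algebraizable at all points of a punctured neighbourhood of $x$ is algebraizable at $x$.\qed
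\end{corollary}

\begin{example}
A complex threefold with klt singularities has quotient singularities outside a discrete set~\cite{GK}. Quotient singularities are algebraic, so every such threefold is locally algebraic.\qed
\end{example}

\subsection{The criterion}

An algebraic germ may well have transcendental moduli along some subvarieties: it suffices to choose a transcendental curve in a two-parameter family of singularities. To obtain a necessary and sufficient condition, we test only the subvarieties that are singled out by the germ itself.

\begin{definition}
A \defn{stratum} of a convergent germ $f$ is an irreducible component of the germ at the origin of a set $\{x: j^k_xf\in\Z\}$, where $k\ge0$ and $\Z\subset J^k$ is a closed $\KK^k$-invariant algebraic subset.
\end{definition}

\begin{lemma}\label{lem:strata}
Every irreducible component of the germ of $\Sigma_f$ is a stratum.
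\end{lemma}

\begin{proof}
Let $\Sv$ be a component, with associated varieties $\Z_k$. The analytic germs
\[
\Sv_k=\{x:j^k_xf\in\Z_k\}
\]
decrease with $k$, so they are constant for $k\ge k_0$. Let $\Sv'$ be a component of $\Sv_{k_0}$ containing $\Sv$. It is a stratum, and its associated varieties are again the $\Z_k$. If $\Sv'\subset\Sigma_f$, then $\Sv'=\Sv$ and we are done.

Suppose not, and choose small irreducible representatives of $\Sv$ and $\Sv'$. Pick a point $x'\in\Sv'\setminus\Sigma_f$ at which $\Sv_{k_0}$ is smooth. By Corollary~\ref{cor:locus}, the germ of $f$ at $x'$ is equivalent to the germ at a point $y'$ of a regular map $f'$, defined on a variety \'etale over $\CC^n$. The equivalence identifies $\Sv'$ near $x'$ with the algebraic set $\{y:j^{k_0}_yf'\in\Z_{k_0}\}$ near $y'$. Let $\mathsf T$ be the irreducible component of this algebraic set through $y'$.

For each $k$, the union of the orbits of the jets $j^k_yf'$, $y\in\mathsf T$, is a dense invariant constructible subset of $\Z_k$. It therefore contains the complement of a proper closed invariant subset $\Z_k'$. By Baire's theorem there is a point $x\in\Sv$ with $j^k_xf\notin\Z'_k$ for all $k$. The varieties
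\[
\mathsf C_k=\{(y,\gamma)\in\mathsf T\times\KK^k\ :\ \gamma\cdot j^k_yf'=j^k_xf\}
\]
are then nonempty, and they form an inverse system. Its limit is nonempty. Indeed, over the uncountable field $\CC$ a decreasing sequence of nonempty constructible sets has a common point; we apply this to the images of the $\mathsf C_k$ in $\mathsf C_0$, restrict to the fibres over a common point, and repeat.

So the germ of $f$ at $x$ is formally equivalent to a germ of $f'$. By Lemmas~\ref{lem:invariance} and~\ref{lem:basechange} we have $x\notin\Sigma_f$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:criterion}
A convergent germ is algebraizable if and only if none of its strata has transcendental moduli.
\end{theorem}

\begin{proof}
If $f$ is not algebraizable, then $\fa_f\neq R$ by Theorem~\ref{thm:kappa}. Any component of $\Sigma_f$ is a stratum by Lemma~\ref{lem:strata}, and has transcendental moduli by Theorem~\ref{thm:minimal}.

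For the converse, we may assume that $f$ is a regular map on a variety \'etale over $\CC^n$. A stratum is then a local branch of an irreducible algebraic subvariety $\mathsf T$. The morphism
\[
\KK^k\times\mathsf T\longrightarrow\Z_k,\qquad(\gamma,y)\longmapsto\gamma\cdot j^k_yf,
\]
is dominant and equivariant. By generic smoothness, its derivative is surjective at $(1,y)$ for general $y\in\mathsf T$. This says that $M_k=T\Z_k$.
\end{proof}

\subsection{Holonomic germs and divergent series}

We say that a formal or convergent germ is \defn{holonomic} if, for every prime $\p$, the tangent space $\Theta$ lies in the $K$-span of the reductions of the logarithmic vector fields. A convergent germ is holonomic whenever $\sA_f$ has finitely many orbits near the origin, since an open part of any subvariety then lies in one orbit. For divisors, this finiteness condition was introduced by Saito~\cite{Saito}.

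\begin{theorem}\label{thm:holonomic}
Every holonomic germ is algebraizable. In particular, a holonomic formal germ is equivalent to a convergent one.
\end{theorem}

\begin{proof}
Fix a prime $\p$ and let $\xi=\sum\xi_i\partial_i$ be logarithmic. Then
\[
\sum_i\bar\xi_i\,j^k(\partial_if)=j^k(\xi f)-\sum_i\bigl(j^k\xi_i-\bar\xi_i\bigr)\,j^k(\partial_if)\ \in\ O_k .
\]
Holonomicity therefore gives $r_k=0$. All moduli are then killed by $\Theta$, so they lie in $\CC$, and $a_k=0$. Thus no prime has transcendental moduli. By Theorem~\ref{thm:minimal} we have $\fa_f=R$, and Theorem~\ref{thm:kappa} applies.
\end{proof}

\begin{example}
If the vector fields on a complex space have locally finitely many orbits, then the space is locally algebraic. This applies to the space underlying any analytic Poisson variety with finitely many symplectic leaves.\qed
\end{example}

\begin{example}[Rank one connections in two variables]
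Let $q=h/g$ with $g,h\in\CC[[x_1,x_2]]$, as in Example~\ref{ex:exp}. A vector field $\xi$ is logarithmic when $\xi g\in(g)$ and $\xi q$ has no pole. The germ $(g,h)$ is holonomic. The condition is clear at the primes $0$ and $\m$, so consider $\p=(y)$ and work in $R_\p$. If $q$ has no pole along $y=0$, then $\partial_2y\,\partial_1-\partial_1y\,\partial_2$ is logarithmic and spans $\Theta$. If it has a pole of order $m\geq1$, the same is true of $y^{m+1}(\partial_2q\,\partial_1-\partial_1q\,\partial_2)$.

So, however badly $g$ and $h$ diverge, the connection $d+dq$ becomes algebraic after a formal change of coordinates and of gauge. This fails in higher rank: the exponential factors $1/y$, $(3+z)/y$ and $4e^z/y$ have Whitney's transcendental moduli along $y=0$.\qed
\end{example}

\section{Local models on compact spaces}\label{sec:compact}

\subsection{Compact families of germs}

To treat singular spaces and structures on manifolds together, we allow the ambient coordinates to be chosen locally.

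\begin{definition}
A \defn{family of germs} over a complex space $\Y$ consists of an open cover $\{\Y_a\}$, closed embeddings of the $\Y_a$ in open sets $\U_a\subset\CC^n$, and holomorphic maps $f_a:\U_a\to V$, such that
\begin{enumerate}
\item the germs of $f_a$ and $f_b$ are equivalent at each point of $\Y_a\cap\Y_b$;
\item the germ of $f_a$ is algebraizable at each point of $\U_a\setminus\Y_a$.
\end{enumerate}
\end{definition}

By the first condition, the orbit of the jet $j^k_yf_a$ depends only on $y\in\Y$. Hence every closed invariant subset of $J^k$ determines a closed analytic subset of $\Y$.

\begin{theorem}\label{thm:compact}
In a family of germs over a compact complex space, every germ is algebraizable.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:locus}, the sets $\Sigma_{f_a}$ glue to a closed analytic subset $\Sigma\subset\Y$. Suppose that it is nonempty, and let $\Sv$ be an irreducible component, with its reduced structure. Choose a smooth point of $\Sigma$ lying on $\Sv$, and a chart containing it. The prime $\p$ of $\Sv$ at this point is minimal over the annihilator of the obstruction class. We will show that $r_k=a_k$ at $\p$ for all $k$, contradicting Theorem~\ref{thm:minimal}.

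Since $\Sv$ is irreducible, the variety $\Z_k$ attached to $\p$ contains the jets at all points of $\Sv$. For the same reason, any proper closed invariant subset of $\Z_k$ determines a nowhere dense analytic subset of $\Sv$.

Let $\theta$ be an invariant rational function on $\Z_k$. Its domain of definition is invariant, so
\[
\tilde\theta(y)=\theta(j^k_yf_a)
\]
is defined outside a nowhere dense analytic subset of $\Sv$, and is independent of the chart. We claim that $\tilde\theta$ is meromorphic on all of $\Sv$. Near any point, choose one point on each local branch of $\Sv$ at which $\tilde\theta$ is defined. As $\Z_k$ is affine, we can write $\theta=P/Q$ with polynomials $P,Q$ such that $Q$ is nonzero at these finitely many jets. Then $\tilde\theta=P(j^kf_a)/Q(j^kf_a)$, and the denominator does not vanish identically on any branch. This proves the claim.

Now take algebraically independent invariants $\theta_1,\dots,\theta_{a_k}$. The functions $\tilde\theta_i$ are algebraically independent, because the moduli embed in $K$. They define a meromorphic map from the compact space $\Sv$ to $(\mathbb{P}^1)^{a_k}$. By Remmert's proper mapping theorem and Chow's theorem~\cite{GR}, its image is an algebraic subvariety whose dimension is the generic rank of the map. Independence forces this subvariety to be the whole target. So the differentials $d\tilde\theta_i$ are generically independent on $\Sv$, and $r_k=a_k$.
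\end{proof}

\begin{corollary}\label{cor:compact}
Every compact complex space is locally algebraic: each of its points has a neighbourhood isomorphic to an open subset of the analytification of a scheme of finite type over $\CC$. Consequently, a germ of a complex space occurs on a compact complex space if and only if it is algebraizable.
\end{corollary}

\begin{proof}
Cover the space by finitely many charts, each defined by finitely many equations in an open set of some $\CC^n$. By adding variables together with the equations that set them to zero, and then adding zero equations, we may assume that all charts have the same numbers of variables and of equations. By Example~\ref{ex:spaces}, the germs of the equations are equivalent on overlaps for $\G=\GL(V)$. Away from the space they are equivalent to a nonzero constant. So they form a family of germs, and Theorem~\ref{thm:compact} applies. Conversely, an algebraic germ occurs on a projective scheme.
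\end{proof}

On a compact manifold we may take $\Y_a=\U_a$. Applying the theorem to products of the representations in Examples~\ref{ex:spaces}--\ref{ex:exp} gives the following.

\begin{corollary}\label{cor:manifold}
Let $\X$ be a compact complex manifold, equipped with finitely many closed complex subspaces, coherent sheaves, meromorphic functions, and polar parts, that is, sections of $\sO_\X(\D)/\sO_\X$ for effective divisors $\D$. Then near each point of $\X$ there are holomorphic coordinates in which all of these objects are defined by algebraic functions.\qed
\end{corollary}

\subsection{Twisted pair groupoids}

We return to the groupoids from which we started. Let $\D$ be an effective divisor on a complex manifold $\X$ of any dimension, with local equation $g$. Blow up $\X\times\X$ along the diagonal copy of the subspace $\D$, and let $\Pair(\X,\D)$ be the open set on which both pullbacks of $g$ generate the exceptional ideal. Dilatations of this kind are familiar in ramification theory~\cite{TSaito}.

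Near the diagonal, $\Pair(\X,\D)$ has coordinates $(x,u)$, in which an arrow has source $x$ and target $x'=x+g(x)u$. The function $g(x')/g(x)$ is holomorphic, and is required to be nonzero. Composition is given by
\[
(x_1',u_2)\cdot(x_1,u_1)=\Bigl(x_1,\ u_1+\frac{g(x_1')}{g(x_1)}\,u_2\Bigr).
\]
This is a Lie groupoid with Lie algebroid $\sT_\X(-\D)$, and for $g=z^k$ on the line it is the twisted pair groupoid of~\cite[\S3.4]{GLP}. The construction commutes with restriction to open sets and with analytification. Corollary~\ref{cor:manifold} therefore supplies algebraic local models in every dimension.

\begin{theorem}
Let $\D$ be an effective divisor on a compact complex manifold $\X$. Every point of $\X$ has a neighbourhood over which $\Pair(\X,\D)$ is isomorphic to the restriction of an algebraic Lie groupoid $\Pair(\X',\D')$ to an analytic open subset of the smooth variety $\X'$.\qed
\end{theorem}

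\begin{example}[Whitney's surface, part III]
Compactness cannot be dropped. If $\D$ is the divisor of Example~\ref{ex:whitney}, then the Lie algebroid $\sT_{\CC^3}(-\D)$ has no algebraic model at the origin, since $\D$ is the vanishing scheme of its anchor. On a compact manifold, the $z$-axis would be part of a compact curve, and the two cross-ratios would be forced to satisfy a polynomial relation.\qed
\end{example}

\end{document}
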